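\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\wt}{\widetilde}

\title{Exotic smooth structures on the exteriors of plane algebraic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the embedded topology of a complex projective plane curve does not determine the diffeomorphism type of its exterior. We construct arbitrarily large families of irreducible curves which are carried to one another by homeomorphisms of the plane, but whose exteriors are pairwise non-diffeomorphic. The curves can be chosen to be Galois conjugate. The method combines a rotation of the base of a pencil with topological surgery and Seiberg--Witten theory.
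\end{abstract}

\section{Introduction}

Let $C$ be an algebraic curve in $\CP^2$ and let $\nu(C)$ be an open regular neighborhood. The compact $4$-manifold $M=\CP^2\setminus\nu(C)$ is called the \emph{exterior} of $C$. Its interior is diffeomorphic to the complement of the curve. Since Zariski \cite{zar}, many pairs of curves have been found which have the same singularities but are embedded differently; see \cite{art}. The basic tool is the braid monodromy. It determines the homotopy type of the affine complement \cite{lib} and the homeomorphism type of the pair $(\CP^2,C)$ \cite{kul-tei,car}, and there is a partial converse \cite{acc}. In order to reach the diffeomorphism type, Sugawara \cite{sug} obtained from it a Kirby diagram for the exterior of an affine curve.

It appears to have been unknown, however, whether the diffeomorphism type of the exterior contains any information beyond the homeomorphism type of $(\CP^2,C)$. The usual invariants of Zariski pairs are topological, and nonsingular curves of a given degree are all smoothly isotopic. We prove that it does.

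\begin{theorem}\label{thm:main}
Let $k\geq5$ be an integer prime to $6$. There are irreducible rational curves $C_\omega\subset\CP^2$ of degree $4k+3$, indexed by the $k$-th roots of unity $\omega$, whose exteriors $M_\omega$ have cyclic fundamental group and satisfy the following.
\begin{enumerate}[(1)]
\item For all $\omega,\omega'$, an orientation-preserving homeomorphism of $\CP^2$ takes $C_\omega$ onto $C_{\omega'}$ and $M_\omega$ onto $M_{\omega'}$.
\item $M_\omega$ and $M_{\omega'}$ are diffeomorphic if and only if $\omega'=\omega^{\pm1}$.
\item The manifolds $M_\omega\#\CP^2$ are all diffeomorphic.
\item The curves $C_\omega$ with $\omega$ primitive are conjugate under $\operatorname{Gal}(\overline{\bQ}/\bQ)$.
\end{enumerate}
\end{theorem}

Thus one topological type of plane curves gives $(k+1)/2$ smooth types of exteriors, and Galois conjugation can change the smooth type while preserving the topological one. By (2), the pairs $(\CP^2,C_\omega)$ are smoothly distinct even after removing small balls around the singular points, so the difference does not come from moduli of singularities. The theorem concerns compact exteriors. We do not decide whether their interiors are diffeomorphic (Remark~\ref{rmk:open}).

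The closest earlier results are due to Hayden. He constructed exotic pairs of holomorphic curves in the $4$-ball \cite{hay1}, and of non-algebraic holomorphic curves in $\bC^2$ \cite{hay2}. Among projective curves, there are pairs which are diffeomorphic but not deformation equivalent \cite{kha-kul} (see also \cite{ren-shu}), and Galois conjugate pairs which are not homeomorphic, even with abelian fundamental group \cite{acm}.

Our starting point is a linking invariant of the kind used in \cite{afg,shi,acm}. We apply a monomial Cremona transformation, after which this invariant is recorded only by some $(-1)$-spheres which are not part of the curve or of its resolution. Diffeomorphisms must respect these spheres, but homeomorphisms need not. Several ingredients are borrowed from $4$-manifold topology. The modification relating our curves is a braiding as in \cite{adk}. Tori which are invisible in homology are detected inside an elliptic surface, following the idea of \cite{fin-ste}. The relation between exotic manifolds and spheres of self-intersection $+1$ is used in \cite{akmr}. The passage from homotopy equivalences to homeomorphisms is the standard surgery argument; see \cite{kir-tay,con-kas}.

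The plan of the paper is the following. In Section~\ref{sec:curves}, we define the curves and study the boundaries of their exteriors. In Section~\ref{sec:top}, we construct the homeomorphisms. In Section~\ref{sec:smooth}, we distinguish the smooth structures and give an example of degree $23$.

\section{A family of rational plane curves}\label{sec:curves}

Throughout the paper we fix $k\geq5$ prime to $6$ and a real number $\alpha>2$, and we put $d=4k+3$. Note that $d$ is odd and that $k$ is prime to $2d$.

\subsection{The curves $G$ and $C_\omega$}

Define
\[
v(t)=\frac{1}{t(t-\alpha)},\qquad w(t)=\frac{v(t^{-1})}{v(t)}=\frac{t^3(t-\alpha)}{1-\alpha t}.
\]
Let $G\subset\bC^2$ be the curve parametrized by $(x,u)=(t+t^{-1},v(t)^k)$. Its equation is
\[
g(x,u)=N(x)u^2-Q(x)u+1=0,
\]
where $N(x)=(1+\alpha^2-\alpha x)^k$, and $Q$ is the polynomial of degree $2k$ given by $Q(t+t^{-1})=v(t)^{-k}+v(t^{-1})^{-k}$. The line $\{u=0\}$ is disjoint from $G$.

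\begin{lemma}\label{lem:nodes}
\begin{enumerate}[(1)]
\item We have $Q^2-4N=(x^2-4)U^2$, where the polynomial $U$ has $2k-1$ simple roots, none of which is a root of $(x^2-4)N$. The singular points of $G$ are $2k-1$ nodes, corresponding to the pairs $\{t,t^{-1}\}$ with $w(t)^k=1$ and $t\neq\pm1$.
\item For some $r>1$, there is a closed disk in $\{|t|>1\}$ containing $\alpha$ which $w$ maps biholomorphically onto $\{|w|\leq r\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $w(\pm1)=1$, $w(\alpha)=0$ and $w'(1)=(2\alpha-4)/(\alpha-1)>0$. So $w$ has a real critical point $t_0\in(1,\alpha)$ with $w(t_0)>1$. Since $w(t^{-1})=w(t)^{-1}$, the point $t_0^{-1}$ is also critical. Together with the double critical points $0$ and $\infty$, these are all six critical points of a map of degree $4$. Hence $w$ has no critical value of modulus one, and $w^k=1$ has $4k$ simple roots. Now (1) follows from $Q^2-4N=v(t^{-1})^{-2k}(w^k-1)^2$.

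On the circle $|t|=1$ we have $|w|=1$. Therefore the component of $\{|w|<1\}$ containing $\alpha$ lies in $\{|t|>1\}$. In this region $\alpha$ is the only zero of $w$, so the component is mapped to the unit disk with degree one. Its boundary is a component of the smooth curve $\{|w|=1\}$. It is not the circle $|t|=1$, on which $w$ is not injective. Enlarging the disk slightly, we obtain (2).
\end{proof}

The map $x=t+t^{-1}$ identifies the disk in (2) with a disk $\Delta$ in the $x$-line, and we use $w$ as a coordinate on $\Delta$. On $\Delta\times\CP^1$ we use the fiber coordinate $s=u/v(t^{-1})^k$. Then the closure of $G$ is given over $\Delta$ by
\begin{equation}\label{eq:local}
\{s=1\}\cup\{s=w^{-k}\}.
\end{equation}
In particular, $G$ has a node over each point of $\Delta$ with $w^k=1$.

\begin{definition}
For a $k$-th root of unity $\omega$, let $a_\omega\in\Delta$ be the point with $w=\omega$. We define $C_\omega\subset\CP^2$ as the closure of the affine curve
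\[
g(a_\omega+yz,\;y^2z)=0.
\]
\end{definition}

\begin{proposition}\label{prop:pi1}
The curve $C_\omega$ is irreducible and rational, of degree $d$. Its exterior $M_\omega$ is spin, has the homotopy type of a $2$-complex, and has fundamental group $\bZ/d$.
\end{proposition}

\begin{proof}
Write $a=a_\omega$. The substitution $(x-a,u)=(yz,y^2z)$ is an isomorphism of tori, and the polynomial $g(a+yz,y^2z)$ equals $1$ on both axes. So $C_\omega$ is birational to $G$. The term $Qu$ has degree $4k+3$, and the term $Nu^2$ has the smaller degree $2k+6$.

Over the complement of a finite set, $x\colon\bC^2\setminus G\to\bC$ is a fiber bundle with the section $u=0$. Loops in this section are null-homotopic in $\bC^2\setminus G$. Hence $\pi_1(\bC^2\setminus G)$ is generated by two meridians in a generic fiber. For a fiber near the simple branch point $x=2$ these meridians are equal, so the group is cyclic.

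Let $m_1,m_2$ be the commuting meridians of $\{x=a\}$ and $\{u=0\}$ near $(a,0)$. The meridians of $\{z=0\}$ and $\{y=0\}$ are $m_1m_2$ and $m_1m_2^2$. Killing the latter two is the same as killing $m_1$ and $m_2$. Thus $\pi_1(M_\omega)$ is a quotient of $\pi_1(\bC^2\setminus G)$, and so it equals $H_1(M_\omega)=\bZ/d$.

The complement of $C_\omega$ is an affine surface, so it has the homotopy type of a $2$-complex. The class $w_2(M_\omega)$ is the reduction of the hyperplane class. On $M_\omega$ this class is killed by the odd number $d$, so $w_2(M_\omega)=0$.
\end{proof}

\subsection{The resolution $X$}

We again write $a=a_\omega$. Consider the toric surface with torus coordinates $(x-a,u)$ whose boundary curves are, in cyclic order,
\[
F,\ L_1,\ L_2,\ B,\ A_{2k},\ A_{2k-1},\dots,A_{-1},\ L_3,\ A_{-2},\dots,A_{-k},\ S.
\]
Here the orders of $(x-a,u)$ along these curves are
\begin{gather*}
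F=(1,0),\quad B=(0,1),\quad A_j=(-1,j),\quad S=(0,-1),\\
L_1=(1,1),\quad L_2=(1,2),\quad L_3=(-2,-3).
\end{gather*}
Consecutive vectors form a basis of $\bZ^2$, so the surface is smooth. The curves $L_1,L_2,L_3$ correspond to $\{z=0\}$, $\{y=0\}$ and the line at infinity. Contracting all other boundary curves gives our plane $\CP^2$.

The closure of $G$ meets the toric boundary as follows. It crosses $A_{2k}$ transversally at $t=\infty$, and $A_{-k}$ transversally at $t=0$. It is tangent to $S$ with order $k$ at $t=\alpha$. It has a node on $F$, with both branches transverse to $F$. We blow up this node once, obtaining an exceptional curve $E$. We blow up the tangency $k$ times, obtaining $R_1,\dots,R_k$ in this order.

Let $X$ be the resulting surface, $\wt C$ the strict transform of $G$, and $D\subset X$ the preimage of $C_\omega$. The components of $D$ are $\wt C$, $E$, the $R_i$, and the toric curves other than $L_1,L_2,L_3$. They span $H_2(X;\bQ)$. The curve $\wt C$ retains the other $2k-2$ nodes of $G$. The divisor $D$ has normal crossings, and $M_\omega$ is the complement of an open plumbing neighborhood $\nu(D)$.

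The dual graph of $D$ has six vertices of valence at least three. They are listed below. In the last column, $[b_1,b_2,\dots]$ denotes a chain of curves of self-intersections $-b_1,-b_2,\dots$ ending in a leaf.

\begin{center}
\begin{tabular}{l|l|l}
vertex & joined to & chains ending in a leaf\\ \hline
$A_{2k}$ & $\wt C$ & $B$: $[2k+2]$\\
 & & $A_{2k-1},\dots,A_{-1}$: $[2,\dots,2,3]$\\
$A_{-k}$ & $\wt C$, $S$ & $A_{-k+1},\dots,A_{-2}$: $[2,\dots,2,3]$\\
$R_k$ & $\wt C$, $S$ & $R_{k-1},\dots,R_1$: $[2,\dots,2]$\\
$E$ & $\wt C$ twice, $S$ through $F$ & none\\
$S$ & $A_{-k}$, $R_k$, $E$ through $F$ & none\\
$\wt C$ & $A_{2k}$, $A_{-k}$, $R_k$, $E$ twice, & none\\
 & itself $2k-2$ times &
\end{tabular}
\end{center}

The four chains have determinants $2k+2$, $4k+3$, $2k-3$ and $k$, and $F^2=-2$. The curves $L_i$ are disjoint from $\wt C$, and
\begin{equation}\label{eq:L}
L_1^2=-2,\qquad L_2^2=L_3^2=-1,\qquad L_1\cdot L_2=1.
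\end{equation}
All intersection numbers among the $L_i$ and the components of $D$ are independent of $\omega$. Finally,
\begin{equation}\label{eq:div}
\operatorname{div}(u)=B+L_1+2L_2-3L_3-S+\sum_{j=-k}^{2k}jA_j-\sum_{i=1}^k iR_i .
\end{equation}
When two roots $\omega,\omega'$ are considered, we write $X',D',\dots$ for the objects belonging to $\omega'$.

\subsection{Diffeomorphisms of the boundary}

\begin{proposition}\label{prop:boundary}
Every diffeomorphism $\varphi\colon\partial M_\omega\to\partial M_{\omega'}$ preserves the orientation. After an isotopy, it extends to a diffeomorphism $\overline{\nu(D)}\to\overline{\nu(D')}$ which takes each component of $D$ onto the component of $D'$ with the same name. There is a sign $\varepsilon$ such that the complex orientation of every component is multiplied by $\varepsilon$.
\end{proposition}

\begin{proof}
Each of the six vertices, together with its chains, gives a Seifert fibered piece of $\partial M_\omega$. Its regular fiber is the meridian of the corresponding curve, and the orders of its exceptional fibers are the determinants of the chains. All six base orbifolds have negative Euler characteristic. On each torus along which pieces are glued, the fibers of the two sides have intersection number $\pm1$ or $\pm2$.

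So this is the JSJ decomposition, and the fibrations are unique up to isotopy. By Waldhausen's theory \cite{wal} (see also \cite{neu}), we may assume that $\varphi$ maps pieces to pieces and fibers to fibers. The pieces are distinguished by their base orbifolds, except for those of $E$ and $S$, and only the first of these two is adjacent to the piece of $\wt C$. Hence $\varphi$ preserves the names of the pieces and of the exceptional fibers.

The exceptional fiber given by $B$ has Seifert invariant $\pm1$ modulo $2k+2$. Reversing the orientation of the $3$-manifold changes the sign of this invariant, so $\varphi$ preserves the orientation. On each piece, $\varphi$ multiplies the orientation of the fibers by a sign. The non-zero intersection numbers of fibers on the gluing tori are preserved, so these signs have a common value $\varepsilon$.

Consider a gluing torus, or the boundary of the solid torus given by a chain. Its first homology is rationally spanned by the two adjacent fibers in the first case. In the second case it is spanned by the adjacent fiber and the meridian of the solid torus. In both cases $\varphi$ induces $\varepsilon$ times the identification given by the plumbing coordinates. We may therefore isotope $\varphi$ so that, over the chains, over $F$, and near the double points of $D$, it is given in plumbing coordinates by the identity if $\varepsilon=1$ and by complex conjugation if $\varepsilon=-1$.

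What remains is a union of circle bundles over compact surfaces. On these, $\varphi$ is isotopic relative to the boundary to a fiber-preserving map, and hence to a bundle map with structure group $O(2)$. Such a map extends linearly over the disk bundles.
\end{proof}

\section{Homeomorphisms of the exteriors}\label{sec:top}

In this section we fix $\omega$ and $\omega'$. We realize $M_\omega$ and $M_{\omega'}$ as blow-downs of two spheres in one manifold, and then compare the blow-downs.

\subsection{Twisting along a disk}

Let $X_1$ be obtained from $X$ by contracting $L_2$. Let $D_1\subset X_1$ be the image of the union of all components of $D$ except $B$, and put $W=X_1\setminus\nu(D_1)$. The curve $B$ meets $D_1$ in one point, so it defines a properly embedded disk in $W$, which we also denote by $B$.

Let $\beta$ be a properly embedded disk in $W$. Then $W$ is obtained from $W\setminus\nu(\beta)$ by attaching a $2$-handle along a meridian of $\beta$, with a framing which we call $0$. We write $W(\beta)$ for the result of attaching this handle with framing $-1$ instead. This operation amounts to blowing up a point of $\beta$ and removing the strict transform of $\beta$. Since $L_2$ is the exceptional curve over a point of $B$, we have
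\[
M_\omega=W(B).
\]

There is a second description of $W(\beta)$. Attach a $2$-handle to $W$ along $\partial\beta$ so that $\beta$ closes up to a sphere of self-intersection $+1$. The attaching circle is a $(+1)$-framed meridian of the $0$-framed circle above, and blowing it down changes the framing $0$ to $-1$. Thus $W(\beta)$ is the blow-down of this sphere.

\subsection{The rotation of $\Delta$}

Since $k$ is prime to $2d$, we can choose an integer $n>0$ with
\begin{equation}\label{eq:n}
n\equiv0\pmod{2d},\qquad e^{2\pi\sqrt{-1}\,n/k}\,\omega=\omega'.
\end{equation}
Take $1<r_1<r_2<r$ and a smooth non-increasing function $c\colon[0,r]\to[0,1]$ which equals $1$ on $[0,r_1]$ and $0$ on $[r_2,r]$. Define a diffeomorphism $h$ of $\Delta\times\CP^1$ by
\[
h(w,s)=\Bigl(\hat w,\ 1+(s-1)\frac{1-\hat w^{-k}}{1-w^{-k}}\Bigr),\qquad \hat w=e^{2\pi\sqrt{-1}\,nc(|w|)/k}\,w .
\]
For $|w|\leq r_1$ we have $\hat w^k=w^k$, and the formula means $h(w,s)=(\hat w,s)$. For $|w|\geq r_2$, the map $h$ is the identity. It preserves $\{s=\infty\}$ and both branches of \eqref{eq:local}.

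Contracting $L_2$ and then $L_1$ in the toric surface gives a compactification of $\bC\times\CP^1$ which does not depend on $\omega$. The surface $X_1$ is obtained from it by blowing up the point $(a_\omega,0)$, the node over $a_\omega$, and the tangency at $(w,s)=(0,\infty)$. Over $|w|<r_1$, the map $h$ is holomorphic and takes these centers to the centers for $\omega'$. So $h$, extended by the identity, lifts to a diffeomorphism $(X_1,D_1)\to(X_1',D_1')$. We may assume that $h(W)=W'$.

The manifold $W'$ now contains two disks $B'$ and $h(B)$ with the same boundary, and
\[
M_{\omega'}=W'(B'),\qquad M_\omega\cong W'(h(B)).
\]
Let $Z$ be obtained from $W'$ by attaching a $2$-handle along $\partial B'$, so that $B'$ closes up to a sphere $\Sigma$ of self-intersection $+1$. Then $Z\cong M_{\omega'}\#\CP^2$ and $\pi_1(Z)=\bZ/d$. Let $\Sigma'\subset Z$ be the sphere obtained from $h(B)$.

Let $T\subset\partial Z$ be the torus formed by the meridians of the branch $\{s=w^{-k}\}$ over the circle $|w|=r_1$. It contains a meridian of the plane curve, so $\pi_1(T)\to\pi_1(Z)$ is surjective. Its preimage in the universal cover $\wt Z$ is therefore a single torus $\wt T$. We put
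\[
\rho=[\wt T]\in H_2(\wt Z)=\pi_2(Z).
\]

\begin{proposition}\label{prop:difference}
With a suitable orientation of $T$ and suitable base paths, we have $[\Sigma']=[\Sigma]+(n/d)\rho$ in $\pi_2(Z)$. In particular, $\Sigma'$ has self-intersection $+1$, and its blow-down is diffeomorphic to $M_\omega$.
\end{proposition}

\begin{proof}
The two disks coincide except over the annulus $r_1\leq|w|\leq r_2$. There $B'$ is the graph $s=0$. By a direct calculation, $h(B)$ is the graph $s=\sigma(w,\zeta^n)$, where
\[
\zeta=e^{2\pi\sqrt{-1}\,c(|w|)},\qquad \sigma(w,\lambda)=\frac{1-\lambda}{w^k-\lambda}.
\]
For $|w|>1$ and $|\lambda|\leq1$, the value $\sigma$ is finite, and
\[
\sigma-1=\frac{1-w^k}{w^k-\lambda},\qquad \sigma-w^{-k}=\frac{\lambda(1-w^k)}{w^k(w^k-\lambda)}.
\]
Thus $(w,\sigma(w,\lambda))$ lies on $G$ only when $\lambda=0$.

The two graphs over the annulus together form a map from a torus to $X_1'\setminus D_1'$. Retracting the annulus to $|w|=r_1$, we homotope it to the map
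\[
(w,\zeta)\longmapsto(w,\sigma(w,\zeta^n)),\qquad |w|=r_1,\ |\zeta|=1.
\]
Next we shrink the circle $|\zeta|=1$ to a small circle around $0$. By the formulas above, the map becomes an $n$-fold covering of $T$ in the direction of the meridian.

This map is trivial on fundamental groups. Indeed, the circle $\zeta=1$ bounds a disk in $B'$, and the $\zeta$-circle is the $n$-th power of a meridian, where $d$ divides $n$. Hence the lifts of $\Sigma$ and $\Sigma'$ which agree on the $2$-handle also agree over $|w|\leq r_1$. Their difference is a lift of the above torus. Since $\wt T\to T$ has degree $d$, this lift represents $(n/d)\rho$.

Finally, $[\Sigma']-[\Sigma]$ is carried by $\partial Z$, so both spheres have the same self-intersection.
\end{proof}

\subsection{The blow-downs of $\Sigma$ and $\Sigma'$}

By \eqref{eq:n}, the coefficient $n/d$ is even. We prove the following general statement.

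\begin{theorem}\label{thm:blowdown}
Let $Z$ be a compact oriented smooth $4$-manifold with connected boundary $Y$, whose fundamental group $\pi$ is cyclic of odd order $d$. Let $T\subset Y$ be an embedded torus such that $\pi_1(T)\to\pi$ is surjective, and let $\rho\in\pi_2(Z)$ be the class of its preimage in $\wt Z$. Let $\Sigma,\Sigma'\subset Z$ be smoothly embedded spheres of self-intersection $+1$ with
\[
[\Sigma']=[\Sigma]+2m\rho,\qquad m\in\bZ.
\]
Suppose that their blow-downs $M,M'$ are spin and have the homotopy type of $2$-complexes. Then the identity of $Y$ extends to a homeomorphism $M\to M'$.
\end{theorem}

Let $i\colon Y\to M$ and $i'\colon Y\to M'$ be the inclusions. Since $T\subset Y$, we may regard $\rho$ as an element of $\pi_2(M)$. It is invariant under $\pi$. Let $\eta\colon S^3\to S^2$ be the Hopf map. For $b\in\pi_3(M)$, we write $i+b$ for the map $Y\to Y\vee S^3\to M$ given by $i$ and $b$.

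\begin{lemma}\label{lem:hopf}
For every integer $\ell$, the map $i+2\ell(\rho\circ\eta)$ is homotopic to $i$.
\end{lemma}

\begin{proof}
The homotopy class of $i+b$ depends only on the image of $b$ in the group of coinvariants $\pi_3(M)_\pi=H^3(Y;\pi_3(M))$. The elements for which $i+b\simeq i$ form a subgroup $I$ of this group. If a homotopy from $i$ to itself is given on the $2$-skeleton of $Y$, then the obstruction to extending it over $Y$ belongs to $I$.

Let $\tau\in H^1(Y;\bZ)$ be the Poincar\'e dual of $T$. Since $\rho$ is invariant, $\tau\otimes\rho$ is represented by a $1$-cocycle on $Y$ with coefficients in $\pi_2(M)$. Alter the constant homotopy of $i$ by this cocycle on the cells $e^1\times[0,1]$. By the cocycle condition, the result extends over the cells $e^2\times[0,1]$. Let $o\in I$ be the obstruction to extending it further.

We calculate the pull-back $\tilde o\in H^3(\wt Y;\pi_3(M))=\pi_3(\wt M)$, where $\wt Y=\partial\wt M$ is connected. The space $\wt M$ is homotopy equivalent to a finite wedge of $2$-spheres. We regard it as the $2$-skeleton of $K=K(\pi_2(M),2)$, which is a product of copies of $\CP^\infty$. Then
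\[
\pi_3(\wt M)\cong\pi_4(K,\wt M)\cong H_4(K,\wt M)\cong H_4(K).
\]
An element of $H_4(K)$ is determined by its values on the products $\theta\theta'$ with $\theta,\theta'\in H^2(K)$. The element $\rho\circ\eta$ corresponds to the image of $[\CP^2]$ under the map extending $\rho\colon\CP^1\to K$. So its value on $\theta\theta'$ is $\theta(\rho)\theta'(\rho)$, up to an overall sign.

The lifted partial homotopy is a map from the $3$-skeleton of $\wt Y\times S^1$ to $\wt M$. It extends to a map $\Psi\colon\wt Y\times S^1\to K$, and $\tilde o$ corresponds to $\pm\Psi_*[\wt Y\times S^1]$. By construction,
\[
\Psi^*\theta=(\theta|_{\wt Y})\times1\pm\theta(\rho)\,\tilde\tau\times\iota,
\]
where $\iota$ generates $H^1(S^1)$ and $\tilde\tau$ is dual to $\wt T$. Since $\langle\tilde\tau\cup\theta|_{\wt Y},[\wt Y]\rangle=\theta(\rho)$, we obtain
\[
\langle\Psi^*\theta\cup\Psi^*\theta',[\wt Y\times S^1]\rangle=\pm2\,\theta(\rho)\theta'(\rho).
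\]
Hence $\tilde o=\pm2(\rho\circ\eta)$. The transfer from $\wt Y$ to $Y$ is the projection $\pi_3(M)\to\pi_3(M)_\pi$, and it takes $\tilde o$ to $d\cdot o$. Therefore the image of $2(\rho\circ\eta)$ lies in $I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:blowdown}]
We first construct a simple homotopy equivalence. The manifold $Z$ is the boundary connected sum of $M$ and a punctured $\CP^2$. Hence $Z$ is simple homotopy equivalent to $M\vee S^2$, where $S^2$ represents $\Sigma$. Under this equivalence the inclusion $Y\to Z$ becomes $i\pm(\Sigma\circ\eta)$.

Let $p\colon Z\to M'$ be the map collapsing $\Sigma'$ to a point, and let $f\colon M\to M'$ be its restriction to the summand $M$. The map $p$ induces a simple homotopy equivalence $Z\cup_{\Sigma'}e^3\to M'$. The $3$-cell is attached along $[\Sigma]+2m\rho$ with $\rho\in\pi_2(M)$, so it cancels the cell $S^2$. Therefore $f$ is a simple homotopy equivalence.

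Since $p_*[\Sigma']=0$, we have $p_*[\Sigma]=-2mf_*\rho$. Composition with $\eta$ is quadratic, and $p$ is the identity on $Y$. Thus
\[
i'\simeq f\circ\bigl(i\pm4m^2(\rho\circ\eta)\bigr)\simeq f\circ i
\]
by Lemma~\ref{lem:hopf}. After a homotopy, we may assume that $f$ is the identity on $Y$.

Next we apply surgery. The topological surgery sequence relative to the boundary is exact for finite fundamental groups \cite[\S11.3]{fre-qui}, and $L^s_5(\bZ[\pi])=0$ for groups of odd order \cite{bak}. So two simple homotopy equivalences to $M'$, relative to $Y$, which have the same normal invariant have sources which are homeomorphic relative to $Y$. The normal invariant lies in
\[
[M'/Y,\,G/\mathrm{TOP}]\cong H^4(M',Y;\bZ)\oplus H^2(M',Y;\bZ/2).
\]
Its first component measures the difference of signatures, and vanishes for a homotopy equivalence.

Since $\pi$ is cyclic of odd order, the map $\pi_2(M')\to H_2(M';\bZ/2)$ is surjective. Choose $e\in\pi_2(M')$ whose reduction is Poincar\'e dual to the second component of the normal invariant of $f$. Consider the pinch map
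\[
M'\longrightarrow M'\vee S^4\longrightarrow M',
\]
where the second map is the identity on $M'$ and is $e$ composed with the generator of $\pi_4(S^2)$ on $S^4$. It is a simple homotopy equivalence relative to $Y$. Its normal invariant is $1+w_2(e)$ times the dual of $e$; see \cite[Theorem~5.1]{coc-hab} and \cite[Theorem~18]{kir-tay}. As $M'$ is spin, this is the normal invariant of $f$. Hence $M$ and $M'$ are homeomorphic relative to $Y$.
\end{proof}

We can now collect the results of this section.

\begin{theorem}\label{thm:top}
An orientation-preserving homeomorphism of $\CP^2$ takes $C_\omega$ onto $C_{\omega'}$ and $M_\omega$ onto $M_{\omega'}$. Moreover, $M_\omega\#\CP^2$ and $M_{\omega'}\#\CP^2$ are diffeomorphic.
\end{theorem}

\begin{proof}
Both connected sums are diffeomorphic to $Z$. By Propositions~\ref{prop:pi1} and \ref{prop:difference} and Theorem~\ref{thm:blowdown}, there is a homeomorphism $M_\omega\to M_{\omega'}$ which is a diffeomorphism on the boundary. By Proposition~\ref{prop:boundary}, after an isotopy it extends to an orientation-preserving homeomorphism $(X,D)\to(X',D')$ which respects the names of the components. The plane is obtained from $X$ by collapsing the connected components of the union of the curves in $D$ other than $\wt C$. So this homeomorphism descends to $\CP^2$.
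\end{proof}

\section{Diffeomorphism types and examples}\label{sec:smooth}

\subsection{Spheres of self-intersection $-1$}

We use two standard facts about the elliptic surfaces $E(m)$; see \cite[Chapters 2, 3 and 8]{gom-sti}.
\begin{itemize}
\item A Lefschetz fibration over a disk, with torus fibers and essential vanishing cycles, embeds fiberwise in $E(m)$ for some $m\geq2$. Indeed, one can add singular fibers until the monodromy is trivial, and the resulting fibration over $S^2$ is some $E(m)$.
\item For $m\geq2$, the Seiberg--Witten basic classes of a blow-up of $E(m)$ form a non-empty finite set of characteristic classes. This set is invariant under orientation-preserving diffeomorphisms. Its elements are orthogonal to the fiber class, which has infinite order.
\end{itemize}

\begin{proposition}\label{prop:spheres}
Let $\Sigma_1,\Sigma_2\subset X\setminus\wt C$ be smoothly embedded oriented spheres of self-intersection $-1$. If they are homologous in $X$, then they are homologous in $X\setminus\wt C$.
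\end{proposition}

\begin{proof}
For a node $q$ of $\wt C$, let $T_q$ be the torus formed by the meridians of $\wt C$ over a small circle around $q$ on one branch. The kernel of $H_2(X\setminus\wt C)\to H_2(X)$ is the image of $H_3(X,X\setminus\wt C)\cong H^1(\wt C)$, and it is generated by these tori. So we can write
\[
[\Sigma_1]-[\Sigma_2]=\sum_q n_q[T_q].
\]
We fix $q$ and show that $n_q=0$.

Let $b$ be the $x$-coordinate of $q$, and put $u_*=(2Nu-Q)(x-b)/U$. By Lemma~\ref{lem:nodes}, the birational map $(x,u)\mapsto(x,u_*)$ is an isomorphism near $q$. It takes $G$ to the curve
\[
u_*^2=(x^2-4)(x-b)^2.
\]
The closure of this curve in the Hirzebruch surface $\mathbb F_2$ is anticanonical, and its only singular point is the node $q$.

Choose a smooth surface $X^+$ with birational morphisms to $X$ and to $\mathbb F_2$, both of which are isomorphisms near $q$. The strict transform $D_0\subset X^+$ of $\wt C$ is singular only at $q$. After moving the spheres off finitely many points, we may regard them as spheres in $X^+\setminus D_0$. For $q'\neq q$, the circle defining $T_{q'}$ bounds a disk in the smooth part of $D_0$, so $T_{q'}$ bounds a solid torus in $X^+\setminus D_0$. Hence
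\begin{equation}\label{eq:nq}
[\Sigma_1]-[\Sigma_2]=n_q[T_q]\quad\text{in }H_2(X^+\setminus D_0).
\end{equation}

In the morphism $X^+\to\mathbb F_2$, we may perform the blow-ups with centers on the strict transform of the curve first. This gives a factorization $X^+\to X_0\to\mathbb F_2$, where $D_0$ is anticanonical in $X_0$, and $X^+\to X_0$ consists of blow-ups away from $D_0$.

By \cite[Proposition~1.3]{ghk}, after blowing up nodes of the anticanonical cycle, the pair $(X_0,D_0)$ is obtained from a toric pair by blowing up smooth points of the boundary. Blowing up nodes does not change the exterior. The exterior of a toric boundary is $T^2\times D^2$, and $T_q$ is isotopic to its fiber. A blow-up at a smooth point of the boundary attaches a $2$-handle along a meridian of that boundary curve. This meridian is an essential simple curve in a fiber, and the framing is $-1$ relative to the fiber; compare \cite[\S5.4]{sym}. So the exterior of $D_0$ in $X_0$ is a Lefschetz fibration over a disk with fiber $T_q$.

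It follows that the exterior of $D_0$ in $X^+$ embeds in a blow-up $V$ of some $E(m)$, $m\geq2$, with $T_q$ representing the fiber class. We identify $H^2(V)$ with $H_2(V)$. For $j=1,2$, the sphere $\Sigma_j$ splits off a summand $\overline{\CP^2}$ from $V$. Complex conjugation on this summand gives a diffeomorphism acting by $\kappa\mapsto\kappa+2(\kappa\cdot\Sigma_j)\Sigma_j$.

Let $\kappa$ be a basic class. We have $\kappa\cdot T_q=\Sigma_j\cdot T_q=0$. By \eqref{eq:nq}, the $\ell$-th power of the composite of the two reflections sends $\kappa$ to
\[
\kappa-2\ell\, n_q(\kappa\cdot\Sigma_2)[T_q].
\]
The number $\kappa\cdot\Sigma_2$ is odd, since $\kappa$ is characteristic. There are only finitely many basic classes, so $n_q=0$.
\end{proof}

\subsection{The invariant of a node}

A node $q$ of $G$ corresponds to a pair of parameters $\{t,t^{-1}\}$. We associate to it the set of $k$-th roots of unity
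\[
w_q=\{w(t),\,w(t)^{-1}\}.
\]
We first show that, for the nodes of $\wt C$, these sets are determined by a homology class in $X\setminus\wt C$.

Among the components in \eqref{eq:div}, only $A_{2k}$, $A_{-k}$ and $R_k$ meet $\wt C$, and their coefficients are divisible by $k$. Let $\xi$ be the divisor obtained from \eqref{eq:div} by omitting these three terms, and let $|\xi|$ be its support. On $X\setminus|\xi|$ the divisor of $u$ is divisible by $k$. So adjoining a $k$-th root of $u$ gives an unramified cyclic covering. Let
\[
\chi\in H^1(X\setminus|\xi|;\bZ/k)
\]
be its class. For a node $q$ of $\wt C$, let $\gamma_q$ be the loop in $\wt C$ which is the image of a path from $t$ to $t^{-1}$ in the normalization.

\begin{lemma}\label{lem:chi}
\begin{enumerate}[(1)]
\item The monodromy of $\chi$ along $\gamma_q$ is $w(t)$.
\item The boundary map
\[
\partial\colon H^1(\wt C;\bZ/k)\cong H_3(X,X\setminus\wt C;\bZ/k)\longrightarrow H_2(X\setminus\wt C;\bZ/k)
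\]
is injective, and it sends $\chi|_{\wt C}$ to $[\xi]$, up to a universal sign.
\end{enumerate}
\end{lemma}

\begin{proof}
On the normalization we have $u=v^k$. Continuing the root $v$ from $t$ to $t^{-1}$ multiplies it by $v(t^{-1})/v(t)=w(t)$. This proves (1).

The map in (2) is injective because $H_3(X;\bZ/k)=0$. By duality, $\chi$ is an element of $H_3(X,|\xi|;\bZ/k)$. Its value on the meridian of a component of $|\xi|$ is the coefficient of that component, so its boundary is $[\xi]$, up to the sign convention for duality. The restriction to $\wt C$ corresponds to the natural map $H_3(X,|\xi|)\to H_3(X,X\setminus\wt C)$, and (2) follows.
\end{proof}

\begin{theorem}\label{thm:smooth}
The exteriors $M_\omega$ and $M_{\omega'}$ are diffeomorphic if and only if $\omega'=\omega^{\pm1}$.
\end{theorem}

\begin{proof}
Since $\alpha$ is real, complex conjugation takes $C_\omega$ to $C_{\omega^{-1}}$. This proves one direction.

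Conversely, suppose that $M_\omega$ and $M_{\omega'}$ are diffeomorphic. By Proposition~\ref{prop:boundary}, there is an orientation-preserving diffeomorphism $\Phi\colon X\to X'$ which takes each component of $D$ onto the corresponding component of $D'$, with a common sign $\varepsilon$. These components span the rational homology, and their intersection numbers with the $L_i$ do not depend on $\omega$. Hence
\[
\Phi_*[L_i]=\varepsilon[L_i']\quad\text{in }H_2(X'),\qquad i=1,2,3.
\]

By \eqref{eq:L}, the classes $L_2$, $L_3$ and $L_1+L_2$ are represented by smooth $(-1)$-spheres disjoint from $\wt C$. The third sphere is obtained by smoothing the intersection point of $L_1$ and $L_2$. Apply Proposition~\ref{prop:spheres} in $X'$ to the images of these spheres under $\Phi$ and to the corresponding spheres for $\omega'$. It shows that the above equalities hold in $H_2(X'\setminus\wt C')$. All other components of $\xi$ are components of $D$. Therefore
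\[
\Phi_*[\xi]=\varepsilon[\xi']\quad\text{in }H_2(X'\setminus\wt C').
\]
By Lemma~\ref{lem:chi}~(2), we obtain $\Phi^*(\chi'|_{\wt C'})=\varepsilon\,\chi|_{\wt C}$.

The homeomorphism $\Phi\colon\wt C\to\wt C'$ takes each node $q$ to a node $q'$, and it takes the homology class of $\gamma_q$ to $\pm[\gamma_{q'}]$. So $w_q=w_{q'}$ by Lemma~\ref{lem:chi}~(1). Thus the lists of the sets $w_q$, counted with multiplicity, are the same for $\wt C$ and $\wt C'$.

The nodes of $\wt C$ are all the nodes of $G$ except the one over $a_\omega$, whose invariant is $\{\omega,\omega^{-1}\}$. The same holds for $\wt C'$ with $\omega'$ in place of $\omega$. The curve $G$ is the same in both cases, so $\{\omega,\omega^{-1}\}=\{\omega',\omega'^{-1}\}$.
\end{proof}

\subsection{Galois conjugation}

\begin{proposition}\label{prop:galois}
For infinitely many integers $\alpha>2$, the curves $C_\omega$ with $\omega$ primitive are Galois conjugate.
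\end{proposition}

\begin{proof}
Let $\omega$ be primitive. We have $a_\omega=t_\omega+t_\omega^{-1}$, where $t_\omega$ is a root of
\begin{equation}\label{eq:quartic}
(t^4-\omega)-\alpha\,t(t^2-\omega).
\end{equation}
Since $\omega\neq1$, the polynomials $t^4-\omega$ and $t(t^2-\omega)$ are coprime. So \eqref{eq:quartic} is irreducible in $\bQ(\omega)[\alpha,t]$. By Hilbert's irreducibility theorem, it remains irreducible over $\bQ(\omega)$ for infinitely many positive integers $\alpha$.

For such $\alpha$, the roots of the quartics \eqref{eq:quartic}, as $\omega$ runs over the primitive $k$-th roots of unity, form a single Galois orbit over $\bQ$. Since $g$ has rational coefficients, the curves $C_\omega$ are conjugate.
\end{proof}

Proposition~\ref{prop:pi1}, Theorems~\ref{thm:top} and \ref{thm:smooth}, and Proposition~\ref{prop:galois} together prove Theorem~\ref{thm:main}.

\begin{example}(Curves of degree $23$)
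Let $k=5$ and $\alpha=4$. Define polynomials $p_m$ by $p_m(t+t^{-1})=t^m+t^{-m}$. The curve $C_\omega$ is given by
\[
(17-4x)^5\,y^4z^2-\Bigl(\sum_{j=0}^5\binom5j(-4)^{5-j}p_{5+j}(x)\Bigr)y^2z+1=0,\qquad x=a_\omega+yz .
\]
Its singular points are eight nodes, a cusp of type $(12,23)$, and one point with four branches. For $\omega=1$ we have $a_\omega=4$.

The three curves with $\omega=1$, $e^{2\pi\sqrt{-1}/5}$ and $e^{4\pi\sqrt{-1}/5}$ have homeomorphic embeddings in $\CP^2$. Their exteriors have fundamental group $\bZ/23$ and are pairwise non-diffeomorphic. Hence Kirby diagrams of these exteriors are pairwise inequivalent, but become equivalent after adding one $(+1)$-framed unknot.

The last two curves are Galois conjugate. Indeed, modulo the prime of $\bZ[\omega]$ over $11$ at which $\omega\equiv3$, the quartic \eqref{eq:quartic} becomes $t^4-4t^3+t-3$. This polynomial has no linear or quadratic factor over $\mathbb F_{11}$.
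\end{example}

\begin{remark}\label{rmk:open}
Two questions are left open. First, Theorem~\ref{thm:smooth} uses the boundary of the exterior. A diffeomorphism between the open manifolds $\CP^2\setminus C_\omega$ need not come from one between the exteriors, and we do not know whether such a diffeomorphism exists when $\omega'\neq\omega^{\pm1}$. Second, Section~\ref{sec:top} uses the finiteness of the fundamental group, so it does not apply to complements in $\bC^2$. In particular, our examples do not settle Hayden's expectation \cite{hay2} that $\bC^2$ contains no exotic pair of algebraic curves.
\end{remark}

\begin{thebibliography}{99}

\bibitem{art} E. Artal Bartolo, Topology of complex plane curves: braid monodromy, local and global problems, arXiv:2604.26596.

\bibitem{acc} E. Artal Bartolo, J. Carmona Ruber, J. I. Cogolludo Agust\'in, Braid monodromy and topology of plane curves, \emph{Duke Math. J.} \textbf{118} (2003), 261--278.

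\bibitem{acm} E. Artal Bartolo, J. I. Cogolludo-Agust\'in, J. Mart\'in-Morales, Triangular curves and cyclotomic Zariski tuples, \emph{Collect. Math.} \textbf{71} (2020), 427--441.

\bibitem{afg} E. Artal Bartolo, V. Florens, B. Guerville-Ball\'e, A topological invariant of line arrangements, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} \textbf{17} (2017), 949--968.

\bibitem{akmr} D. Auckly, H. J. Kim, P. Melvin, D. Ruberman, Stable isotopy in four dimensions, \emph{J. Lond. Math. Soc.} \textbf{91} (2015), 439--463.

\bibitem{adk} D. Auroux, S. K. Donaldson, L. Katzarkov, Luttinger surgery along Lagrangian tori and non-isotopy for singular symplectic plane curves, \emph{Math. Ann.} \textbf{326} (2003), 185--203.

\bibitem{bak} A. Bak, Odd dimension surgery groups of odd torsion groups vanish, \emph{Topology} \textbf{14} (1975), 367--374.

\bibitem{car} J. Carmona Ruber, \emph{Monodrom\'ia de trenzas de curvas algebraicas planas}, Ph.D. thesis, Universidad de Zaragoza, 2003.

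\bibitem{coc-hab} T. D. Cochran, N. Habegger, On the homotopy theory of simply connected four manifolds, \emph{Topology} \textbf{29} (1990), 419--440.

\bibitem{con-kas} A. Conway, D. Kasprowski, 4-manifolds with a given boundary, arXiv:2510.18836.

\bibitem{fin-ste} R. Fintushel, R. J. Stern, Surfaces in 4-manifolds, \emph{Math. Res. Lett.} \textbf{4} (1997), 907--914.

\bibitem{fre-qui} M. H. Freedman, F. Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem{gom-sti} R. E. Gompf, A. I. Stipsicz, \emph{4-manifolds and Kirby calculus}, Grad. Stud. Math. 20, Amer. Math. Soc., 1999.

\bibitem{ghk} M. Gross, P. Hacking, S. Keel, Mirror symmetry for log Calabi--Yau surfaces I, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{122} (2015), 65--168.

\bibitem{hay1} K. Hayden, Exotically knotted disks and complex curves, arXiv:2003.13681.

\bibitem{hay2} K. Hayden, Corks, covers, and complex curves, arXiv:2107.06856.

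\bibitem{kha-kul} V. Kharlamov, Vik. S. Kulikov, Diffeomorphisms, isotopies, and braid monodromy factorizations of plane cuspidal curves, \emph{C. R. Acad. Sci. Paris S\'er. I Math.} \textbf{333} (2001), 855--859.

\bibitem{kir-tay} R. C. Kirby, L. R. Taylor, A survey of 4-manifolds through the eyes of surgery, in \emph{Surveys on surgery theory, Vol. 2}, Ann. of Math. Stud. 149, Princeton University Press, 2001, 387--421.

\bibitem{kul-tei} Vik. S. Kulikov, M. Teicher, Braid monodromy factorizations and diffeomorphism types, \emph{Izv. Math.} \textbf{64} (2000), 311--341.

\bibitem{lib} A. Libgober, On the homotopy type of the complement to plane algebraic curves, \emph{J. Reine Angew. Math.} \textbf{367} (1986), 103--114.

\bibitem{neu} W. D. Neumann, A calculus for plumbing applied to the topology of complex surface singularities and degenerating complex curves, \emph{Trans. Amer. Math. Soc.} \textbf{268} (1981), 299--344.

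\bibitem{ren-shu} P. Ren, E. Shustin, Anti-Zariski pairs, arXiv:2606.20268.

\bibitem{shi} T. Shirane, A note on splitting numbers for Galois covers and $\pi_1$-equivalent Zariski $k$-plets, \emph{Proc. Amer. Math. Soc.} \textbf{145} (2017), 1009--1017.

\bibitem{sug} S. Sugawara, Handle decompositions and Kirby diagrams for the complements of plane algebraic curves, arXiv preprint, 2023.

\bibitem{sym} M. Symington, Four dimensions from two in symplectic topology, in \emph{Topology and geometry of manifolds}, Proc. Sympos. Pure Math. 71, Amer. Math. Soc., 2003, 153--208.

\bibitem{wal} F. Waldhausen, Eine Klasse von 3-dimensionalen Mannigfaltigkeiten I, II, \emph{Invent. Math.} \textbf{3} (1967), 308--333; \textbf{4} (1967), 87--117.

\bibitem{zar} O. Zariski, On the problem of existence of algebraic functions of two variables possessing a given branch curve, \emph{Amer. J. Math.} \textbf{51} (1929), 305--328.

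\end{thebibliography}

\end{document}
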